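\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\title[Subadditive functions and counting]{Subadditive functions and counting in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an acylindrically hyperbolic group, an arbitrary finite generating set, and a subadditive function $\phi$, we show that $\phi(g)/n$ converges in probability to a constant when $g$ is uniform in the ball of radius $n$. For displacement and translation length in a non-elementary hyperbolic action with a WPD element, the constant is positive and deviations are exponentially rare. In every Cayley graph of a mapping class group, pseudo-Anosov elements are therefore exponentially generic, and we show that their stretch factors obey a law of large numbers. The main theorem extends a result known for hyperbolic groups.
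\end{abstract}

\maketitle

\section{Introduction}

A uniformly chosen element of length $n$ in a free group is given by $n$ steps of a Markov chain. Kingman's theorem then yields a law of large numbers for counting: if $\phi(gh)\le\phi(g)+\phi(h)$ for all $g,h$, then $\phi(g)/n$ is close to a constant for most $g$ of length $n$ (see \cite{KKS}). The same holds in a non-elementary hyperbolic group with any finite generating set. Calegari and Fujiwara \cite{CF} proved this for other word lengths, Gekhtman, Taylor and Tiozzo \cite{GTT1} for displacement in a hyperbolic space, and Cantrell and Sert \cite{CS} for all subadditive functions. Some hypothesis on the group is needed. In $F_2\times F_2$ with its standard generators, the length of the first coordinate divided by $n$ is asymptotically uniform on $[0,1]$.

We study the problem for acylindrically hyperbolic groups, which include mapping class groups and $\mathrm{Out}(F_r)$. Here even the type of a typical element was long unknown. Farb \cite{Farb} conjectured that pseudo-Anosov elements are generic in every Cayley graph of a mapping class group. Choi \cite{Choi2} proved this, with an error smaller than any power of $n$, and then proved genericity of Morse elements in all acylindrically hyperbolic groups \cite{Choi3}. Exponential rates were obtained when the Cayley graph has a strongly contracting element \cite{Yang2}, and for specially chosen generating sets \cite{Choi1,DMZ}. Limit laws for displacement were obtained in the presence of a suitable finite automaton \cite{GTT2}.

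We prove the law of large numbers for every subadditive function, every acylindrically hyperbolic group and every finite generating set (Theorem~\ref{thm:main}). For a non-elementary action on a hyperbolic space with a WPD element, we prove that displacement and translation length are both $(\ell+o(1))n$ for one constant $\ell>0$, with exponentially rare deviations (Theorem~\ref{thm:hyp}). This gives the exponential form of Farb's conjecture and its analogue for $\mathrm{Out}(F_r)$. We also show that a typical mapping class of length $n$ has stretch factor $e^{(\ell_T+o(1))n}$ for a constant $\ell_T>0$ (Corollary~\ref{cor:stretch}). For random walks, the corresponding laws are proved in \cite{MT,DH}.

On the way we show that all these Cayley graphs have purely exponential growth and are growth tight in the sense of \cite{GH}. Both facts are known for hyperbolic groups \cite{Coo,AL} and in the presence of a strongly contracting element \cite{Yang1,ACT}. We know of no earlier proof of any of these results for arbitrary generating sets of this class of groups. The subject is active, however, and our claim of novelty concerns above all the limit laws.

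It helps to recall how the hyperbolic case is proved. Normal forms are the paths in a finite graph, and each component of maximal entropy carries a Markov measure to which Kingman's theorem applies. Different components might give different constants, and ergodicity of the Patterson--Sullivan measure is used to exclude this. In our setting no such graph is known. Pseudo-Anosov axes need not be strongly contracting either \cite{RV}, so the length of a product of well aligned elements is easy to bound only from above.

We replace the boundary argument by an idea from Yoo's work on relative equilibrium states \cite{Yoo}, which builds on an observation of Antonioli \cite{Ant}. Yoo splices typical points of two distinct ergodic measures at occurrences of a fixed transition block. A splice has bounded cost. Long blocks of the two measures can be told apart, so the choices made in splicing can almost be read off from the result. These choices then contribute more entropy than the splices cost, which is impossible for maximizing measures. No rate in the ergodic theorem is required.

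In our proof, a high power of a WPD element plays the part of the transition block. We take an element of length about $N$ that is typical for a measure of maximal entropy, and splice an atypical element into it at any of $N$ places. If atypical elements made up a definite proportion of the group, the results would overfill a ball. The difficulty is that only a group element is produced, and its geodesic words may bear no resemblance to the word we wrote down. We recover the place of insertion in the hyperbolic space instead, from the translates of the transition block that lie along the new element. All but a small density of these are close, in the word metric, to any path representing the element, and this suffices.

\section{Background}

Throughout, $G$ is an acylindrically hyperbolic group with a finite symmetric generating set $S$. We write $|g|$ for word length, $S_n$ and $B_n$ for the sphere and ball of radius $n$, and $\nu_n$ for the uniform probability on $S_n$. Since $\#S_n$ is submultiplicative, the growth rate
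\[
\omega=\lim_n\tfrac1n\log\#S_n
\]
exists and $\#S_n\ge e^{\omega n}$. It is positive because $G$ contains a free group of rank two. A sequence is \emph{exponentially small} if it is $O(e^{-\kappa n})$ for some $\kappa>0$.

Order $S$. The \emph{normal form} of $g$ is its lexicographically least geodesic word. Subwords of normal forms are normal forms. Let $g[i,j]$ be the element spelled by the letters $i+1,\dots,j$ of the normal form of $g$, and let $g[j]=g[0,j]$.

A function $\phi:G\to\mathbb R$ is \emph{subadditive} if $\phi(gh)\le\phi(g)+\phi(h)$ for all $g,h$. With $M=\max(1,\max_S\phi)$, it satisfies
\begin{equation}\label{eq:lip}
|\phi(ygy')-\phi(g)|\le M(|y|+|y'|).
\end{equation}
Examples are the word length for another finite generating set, the displacement of a point under any isometric action, and $\log\|\rho(g)\|$ for a linear representation $\rho$.

Let $G$ act by isometries on a geodesic Gromov hyperbolic space $X$ with base point $o$. Put
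\[
d(g,h)=d_X(go,ho),\qquad \|g\|=d(1,g),\qquad \tau(g)=\lim_k\|g^k\|/k .
\]
The Gromov product is $(g|h)_p=\frac12(d(p,g)+d(p,h)-d(g,h))$, and we abbreviate $(g|h)_1$ to $(g|h)$. Fix $\delta>0$ such that
\begin{equation}\label{eq:hyp}
(g|h)_p\ge\min\{(g|y)_p,(y|h)_p\}-\delta\qquad\text{for all }g,h,y,p.
\end{equation}
With $L=\max(1,\max_S\|s\|)$ we have $\|g\|\le L|g|$.

\begin{definition}
An element $f$ is \emph{loxodromic} if $\tau(f)>0$. It is then \emph{WPD} if for every $r$ the set
\[
\{y\in G:\|y\|\le r,\ d(f^k,yf^k)\le r\}
\]
is finite for all sufficiently large $k$. The action is \emph{admissible} if there are loxodromic elements $f,b$ with disjoint pairs of fixed points in $\partial X$, and $f$ is WPD.
\end{definition}

This form of the WPD condition agrees with the original one of \cite{BF}; see \cite[Section 6.1]{DGO}. A group is acylindrically hyperbolic exactly when it has an admissible action \cite[Theorems 1.1 and 1.2]{Osin}. We fix such an action together with $f$ and $b$. The letter $C$ denotes constants that depend only on these data, on $S$, and on the element $F$ chosen below.

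\section{Markers}

The element $b$ fixes neither endpoint of $f$. Hence there is $c_0$ with $(f^k|bf^k)\le c_0$ and $(f^{-k}|bf^{-k})\le c_0$ for all $k\ge0$. Put
\[
c_1=c_0+\|b\|+\delta,\qquad D=2c_1+\delta,\qquad D_i=D+i\delta,\qquad r_0=2+6D_3+2\delta.
\]
Fix a positive power $F$ of $f$ such that $\lambda=\|F\|>2D_3$ and the set
\begin{equation}\label{eq:wpd}
\{y:\|y\|\le r_0,\ d(F,yF)\le r_0\}
\end{equation}
is finite. Every sufficiently high power will do.

\begin{definition}
For $u,g,h\in G$, write $v=uF$ and
\[
\Delta_u(g,h)=\tfrac12\bigl(d(g,u)+\lambda+d(v,h)-d(g,h)\bigr).
\]
Let $\Gamma_i(g,h)$ be the set of $u$ with $\Delta_u(g,h)\le D_i$. Its elements are \emph{markers} of $(g,h)$, and $d(g,u)$ is the \emph{position} of the marker $u$.
\end{definition}

We have $\Gamma_i(yg,yh)=y\Gamma_i(g,h)$ and
\begin{equation}\label{eq:defect}
\Delta_u(g,h)=(g|v)_u+(g|h)_v=(g|h)_u+(u|h)_v .
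\end{equation}
For $i\le3$ all positions lie in $[0,d(g,h)]$, because $\lambda>2D_3$.

\begin{lemma}\label{lem:sparse}
At most $C(l+1)$ markers in $\Gamma_3(g,h)$ have their position in a given interval of length $l$. In particular $\#\Gamma_3(g,h)\le C(d(g,h)+1)$.
\end{lemma}
\begin{proof}
Let $u,u'$ be markers with positions in $[t,t+1]$. By \eqref{eq:defect}, both $(u|h)_g$ and $(u'|h)_g$ are at least $t-D_3$. So $(u|u')_g\ge t-D_3-\delta$, and $d(u,u')\le2+2D_3+2\delta$.

The distances from $g$ to $v=uF$ and $v'=u'F$ lie in $[t+\lambda-2D_3,\,t+\lambda+1]$. Both $(v|h)_g$ and $(v'|h)_g$ are at least $t+\lambda-3D_3$. In the same way we get $d(v,v')\le r_0$. Thus $u^{-1}u'$ belongs to the finite set \eqref{eq:wpd}.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $u\in\Gamma_i(g,h)$ have position $t$.
\begin{enumerate}
\item[(a)] If $(q'|h)_g\ge t+\lambda$, then $u\in\Gamma_{i+1}(g,q')$.
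\item[(b)] If $(q|h)_g\le t-2D_i$, then $u\in\Gamma_{i+1}(q,h)$.
\item[(c)] If $(q|h)_g\le t-2D_i-3\delta$ and $(q'|h)_g\ge t+\lambda$, then $u\in\Gamma_{i+2}(q,q')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $(v|h)_g\le d(g,v)\le t+\lambda$, inequality \eqref{eq:hyp} gives $(v|q')_g\ge(v|h)_g-\delta$. Equivalently, $(g|q')_v\le(g|h)_v+\delta$. Now use \eqref{eq:defect}.

(b) We have $(q|g)_h=d(g,h)-(q|h)_g\ge d(h,v)+\lambda$. So the proof of (a) applies with $g,h$ interchanged and $u,v$ interchanged.

(c) By (a), $u\in\Gamma_{i+1}(g,q')$. Since $(q'|h)_g>(q|h)_g+\delta$, inequality \eqref{eq:hyp} forces $(q|q')_g\le(q|h)_g+\delta\le t-2D_{i+1}$. Apply (b) to the pair $(g,q')$.
\end{proof}

Any two elements can be joined across a marker. Concatenation lemmas of this kind are standard; see for instance \cite{Yang1,FS}.

\begin{lemma}\label{lem:splice}
For all $g,h$ there are $s\in\{1,b\}$ and $s'\in\{1,b^{-1}\}$ such that $gs\in\Gamma_0(1,gsFs'h)$.
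\end{lemma}
\begin{proof}
By \eqref{eq:hyp} and the choice of $c_0$, we can choose $s,s'$ such that $(g^{-1}|sF)$ and $(h|(Fs')^{-1})$ are at most $c_0+\delta$. Then
\[
\|gsF\|\ge\|gs\|+\lambda-2c_1,\qquad \|Fs'h\|\ge\lambda+\|s'h\|-2c_1 .
\]
For $u=gs$, $v=uF$ and $z=vs'h$, this says $(1|v)_u\le c_1$ and $(u|z)_v\le c_1$. Since $(1|u)_v\ge\lambda-c_1>c_1+\delta$, inequality \eqref{eq:hyp} forces $(1|z)_v\le c_1+\delta$. By \eqref{eq:defect}, $\Delta_u(1,z)\le D$.
\end{proof}

Fix such a choice for each pair and write $g*h=gsFs'h$. We call $gs$ the \emph{splice marker}. With $c=|F|+2|b|$ we have $|g*h|\le|g|+|h|+c$. The element $g*h$ and the splice marker determine $(g,h)$ up to four possibilities.

The next lemma is a form of the superlinear divergence of WPD elements, as used in \cite{GS,Choi3}.

\begin{lemma}\label{lem:track}
For every $m\ge1$ there is $R=R(m)$ with the following property. Let $1=y_0,y_1,\dots,y_N=z$ be any path in the Cayley graph. Apart from at most $C(N/m+1)$ \emph{exceptional} markers, each $u\in\Gamma_1(1,z)$ can be given an index $j(u)$ such that
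\[
|y_{j(u)}^{-1}u|\le R,\qquad\text{and}\qquad j(u)\le j(u')\ \text{ whenever }\ \|u\|\le\|u'\| .
\]
\end{lemma}
\begin{proof}
For $0\le i\le\lceil N/m\rceil$ let $q_i=y_{\min(im,N)}$ and $\pi_i=(q_i|z)$. The first $\pi_i$ is $0$ and the last is $\|z\|$. Call $u$ exceptional if $\|u\|$ is within $K=\lambda+2D_1+3\delta$ of some $\pi_i$. Lemma~\ref{lem:sparse} bounds the number of these.

For any other $u$, let $i$ be least with $\pi_{i+1}>\|u\|$, and set $j(u)=im$. This is monotone in $\|u\|$. We have $\pi_i<\|u\|-K$ and $\pi_{i+1}>\|u\|+K$, so $u\in\Gamma_3(q_i,q_{i+1})$ by Lemma~\ref{lem:transfer}(c). Hence $q_i^{-1}u$ lies in $\bigcup_{y\in B_m}\Gamma_3(1,y)$. This set is finite, so it is contained in some $B_R$.
\end{proof}

\section{Growth of spheres}

\begin{lemma}\label{lem:few}
For $k\ge0$ let $H_k=\{h:\#\Gamma_1(1,h)\le k\}$. Then
\[
\sum_{h\in H_k}e^{-\omega|h|}\le C(k+1).
\]
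In particular, $\sum_{\|h\|\le t}e^{-\omega|h|}\le C(t+1)$ for all $t\ge0$.
\end{lemma}
\begin{proof}
We claim that $(g,h)\mapsto g*h$ is at most $C(k+1)$-to-one on $G\times H_k$. Fix $z$ in the image, and take a representation $z=g*h$ whose splice marker $u$ has the least position. Put $q=zh^{-1}$, so that $(q|z)\le\|q\|\le\|u\|+\lambda+\|b\|$.

Let $u'$ be the splice marker of another representation. If $\|u'\|\ge\|u\|+\lambda+\|b\|+2D$, then Lemma~\ref{lem:transfer}(b) puts $u'$ in $\Gamma_1(q,z)=q\Gamma_1(1,h)$, a set of at most $k$ elements. By Lemma~\ref{lem:sparse} there are at most $C$ other possibilities for $u'$. This proves the claim.

For $\beta>\omega$ the sum $P=\sum_ge^{-\beta|g|}$ is finite, and the claim gives
\[
P\sum_{h\in H_k}e^{-\beta|h|}\le C(k+1)e^{\beta c}P .
\]
Cancel $P$ and let $\beta$ decrease to $\omega$. The last assertion follows from Lemma~\ref{lem:sparse}.
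\end{proof}

\begin{theorem}\label{thm:growth}
There is $Q\ge1$ such that $e^{\omega n}\le\#S_n\le Qe^{\omega n}$ for all $n$.
\end{theorem}
\begin{proof}
Let $a_j=e^{-\omega j}\#S_j$. Since $\|h\|\le Ln$ on $B_n$, Lemma~\ref{lem:few} gives a constant $C_0$ with $\sum_{j\le n}a_j\le C_0(n+1)$. So at most a third of the indices $0\le j\le n$ have $a_j>3C_0$. Some $j$ therefore has both $a_j$ and $a_{n-j}$ at most $3C_0$. Then $a_n\le a_ja_{n-j}\le9C_0^2$.
\end{proof}

In particular $\#B_n\le Ce^{\omega n}$. The uniform measure on $B_n$ is a mixture of the $\nu_j$ in which $\nu_j$ has weight at most $Qe^{-\omega(n-j)}$. So each limit law and exponential estimate proved below for spheres also holds for balls.

\begin{corollary}\label{cor:cut}
\begin{enumerate}
\item[(a)] Cut the normal form of a $\nu_n$-random element into $r$ consecutive pieces of lengths $n_1,\dots,n_r$. Their joint law is at most $Q^r\,\nu_{n_1}\otimes\dots\otimes\nu_{n_r}$.
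\item[(b)] If $E\subset S_n$ and $j\le n$, then $e^{-\omega j}\#\{g[j]:g\in E\}\ge\nu_n(E)/Q$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), each tuple has probability at most $e^{-\omega n}\le Q^r/\prod_i\#S_{n_i}$. For (b), at most $Qe^{\omega(n-j)}$ elements of $S_n$ share a given prefix of length $j$.
\end{proof}

The next corollary will turn small probabilities into exponentially small ones.

\begin{corollary}\label{cor:blocks}
Let $0<\theta<1$. For each $p\in G$ let $J_p\subset S_n$ satisfy $\nu_n(J_p)\le(4Q)^{-1/\theta}$. For $g\in S_N$ and $r=\lfloor N/n\rfloor$, call $i\in\{1,\dots,r\}$ \emph{bad} if $g[(i-1)n,in]\in J_{g[(i-1)n]}$. The $\nu_N$-probability that at least $\theta r$ indices are bad is at most $Q2^{-r}$.
\end{corollary}
\begin{proof}
If the pieces were independent and uniform, successive conditioning would bound by $(4Q)^{-r}$ the probability that a prescribed set of at least $\theta r$ indices are all bad. There are at most $2^r$ such sets, and Corollary~\ref{cor:cut}(a) costs a factor $Q^{r+1}$.
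\end{proof}

Growth tightness is not needed later, but it shows the insertion argument in its simplest form.

\begin{corollary}\label{cor:tight}
If $H$ is an infinite normal subgroup of $G$, then the growth rate of $G/H$ with respect to the image of $S$ is less than $\omega$.
\end{corollary}
\begin{proof}
In a non-elementary acylindrical action of $G$ on a hyperbolic space, $H$ contains a loxodromic element $y$ \cite[Theorem 1.1 and Lemma 7.1]{Osin}. The centralizer $Z$ of $y$ contains $\langle y\rangle$ with finite index \cite[Lemma 6.5 and Corollary 6.6]{DGO}. As $|y^k|$ grows linearly, $\sum_{z\in Z}e^{-\omega|z|}<\infty$.

Let $T_n\subset S_n$ contain one lift of each element of length $n$ in $G/H$. Map $(w,i)\in T_n\times\{0,\dots,n\}$ to $w[0,i]\,y\,w[i,n]\in B_{n+|y|}$. The image modulo $H$ determines $w$. For $i\le j$, the pairs $(w,i)$ and $(w,j)$ have the same image only if $w[i,j]\in Z$. Given $i$ and $z$, at most $Q^2e^{\omega(n-|z|)}$ elements $w$ have $w[i,i+|z|]=z$. So there are $O(ne^{\omega n})$ ordered pairs of arguments with equal images.

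The Cauchy--Schwarz inequality gives $(n\,\#T_n)^2=O(ne^{2\omega n})$. Hence $\#T_n<e^{\omega n}$ for some $n$, and submultiplicativity of $\#T_n$ finishes the proof.
\end{proof}

\section{The shift of normal forms}

Let $\Sigma\subset S^{\mathbb Z}$ be the subshift of sequences all of whose finite subwords are normal forms. It is the decreasing intersection of the shifts of finite type obtained by imposing this condition up to a given length. Each of these has entropy at least $\omega$, since it locally admits all normal forms. So $\Sigma$ has entropy at least $\omega$ \cite[Section 4.4]{LM}, and by counting words it has entropy exactly $\omega$.

Fix an ergodic measure $\mu$ on $\Sigma$ of entropy $\omega$. For $x\in\Sigma$ write $x[n]=x_1\cdots x_n\in S_n$. The following estimate is the usual one of Adler--Weiss and Bowen \cite{Bowen}.

\begin{lemma}\label{lem:big}
If $W\subset S_n$ and $\mu\{x:x[n]\in W\}\ge\frac12$, then $\#W\ge e^{\omega n}/(4Q)$.
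\end{lemma}
\begin{proof}
Let $p\ge\frac12$ be the measure in question. The entropy of the random variable $x[n]$ is at least $\omega n$, so
\[
\omega n\le\log2+p\log\#W+(1-p)\log(Qe^{\omega n}).
\]
Thus $e^{-\omega n}\#W\ge2^{-1/p}Q^{-(1-p)/p}\ge1/(4Q)$.
\end{proof}

\begin{definition}
A set $E\subset G$ is \emph{avoided} if for every $R$ and $\mu$-almost every $x$, there are only finitely many $j$ with $x[j]\in B_REB_R$.
\end{definition}

\section{Proof of the main theorem}

\begin{lemma}\label{lem:insert}
Let $E$ be avoided, and let $E_k=\{a\in E:k\le\|a\|<k+1\}$. Then
\[
\lim_{k\to\infty}\sum_{a\in E_k}e^{-\omega|a|}=0 .
\]
\end{lemma}
\begin{proof}
Fix $m$, let $R=R(m)$ be given by Lemma~\ref{lem:track}, and put $\widehat E_k=B_{R+c}E_kB_{R+c}$. Let
\[
\eta_k=\mu\{x:x[j]\in\widehat E_k\text{ for some }j\ge0\}.
\]
Every element of $\widehat E_k$ has length at least $k/L-2(R+c)$. Since $E$ is avoided, $\eta_k\to0$ as $k\to\infty$.

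Fix $k\ge3D+3\|b\|$. For $w\in S_n$, call an index $0\le i\le n$ \emph{suspect} if $w[i,j]\in\widehat E_k$ for some $i\le j\le n$. Let $W_n$ be the set of $w\in S_n$ with at most $2(n+1)\eta_k$ suspect indices. Invariance of $\mu$ and Markov's inequality show that $x[n]\in W_n$ with probability at least $\frac12$. By Lemma~\ref{lem:big}, $\#W_n\ge e^{\omega n}/(4Q)$.

Let $A$ be a finite nonempty subset of $E_k$, let $n_A=\max_A|a|$, and let $N>n_A$. Consider the triples $(w,i,a)$ with
\[
a\in A,\qquad w\in W_{N-|a|},\qquad 0\le i\le|w| .
\]
Their number is at least
\begin{equation}\label{eq:triples}
\frac{(N-n_A)\,e^{\omega N}}{4Q}\sum_{a\in A}e^{-\omega|a|}.
\end{equation}
Write $g=w[0,i]$ and $h=w[i,|w|]$, and map the triple to
\[
z=(g*a)*h=g\,(s_1Fs_2)\,a\,(s_3Fs_4)\,h\in B_{N+2c}.
\]
We will bound the number of triples that give the same $z$.

We first locate the two splice markers $u=gs_1$ and $u'=(g*a)s_3$. By construction $u'\in\Gamma_0(1,z)$ and $u\in\Gamma_0(1,g*a)$. The second fact gives
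\[
\|u\|+\lambda+k-\|b\|-2D\le\|g*a\|\le\|u\|+\lambda+k+\|b\|+1 .
\]
Since $d(u',g*a)\le\|b\|$, the first fact gives
\[
(g*a\,|\,z)\ge\|u'\|-D-\|b\|\ge\|g*a\|-D-2\|b\|\ge\|u\|+\lambda .
\]
So $u\in\Gamma_1(1,z)$ by Lemma~\ref{lem:transfer}(a). Moreover
\begin{equation}\label{eq:gap}
0<k+\lambda-2\|b\|-2D\le\|u'\|-\|u\|\le k+\lambda+2\|b\|+1 .
\end{equation}
The data $z,u,u',s_1,\dots,s_4$ determine $g,a,h$, and hence $w=gh$ and $i=|g|$. By \eqref{eq:gap} and Lemma~\ref{lem:sparse}, once $z$ is given, \emph{either one of $u,u'$ determines the triple up to $C$ possibilities}.

Now fix $z$ and one triple $(w,i,a)$ that gives it. Let $y_0,\dots,y_{N'}$ be the path from $1$ to $z$ spelled by the normal forms of $g$, $s_1Fs_2$, $a$, $s_3Fs_4$ and $h$. Then $N'\le N+2c$. The path spells $g$ on $[0,i]$ and spells $h$ on $[i',N']$, where $i'-i\le n_A+2c$. Apply Lemma~\ref{lem:track} to this path.

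Take any triple that gives $z$, with inserted element $\tilde a$ and splice markers $\tilde u,\tilde u'$. For at most $C(N/m+1)$ triples, one of these markers is exceptional. For the remaining triples put $j=j(\tilde u)$ and $j'=j(\tilde u')$. Then $j\le j'$ by \eqref{eq:gap}. Since $\tilde u^{-1}\tilde u'\in B_c\tilde aB_c$, we also have $y_j^{-1}y_{j'}\in\widehat E_k$. There are three cases.

Suppose that $j'\le i$ or $j\ge i'$. Then $y_j^{-1}y_{j'}$ is spelled by a subword of the normal form of $w$, which therefore begins at a suspect index. This leaves at most $2(N+1)\eta_k+1$ values of $j$, and each allows at most $\#B_R$ values of $\tilde u$.

Suppose that $i<j<i'$. Then there are at most $(n_A+2c)\#B_R$ values of $\tilde u$.

Suppose that $j\le i<j'$. Let $T$ be the greatest position of a non-exceptional marker whose index is at most $i$. Monotonicity of the index gives $\|\tilde u\|\le T<\|\tilde u'\|$. By \eqref{eq:gap} and Lemma~\ref{lem:sparse}, there are at most $C(k+1)$ values of $\tilde u$.

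Altogether, the number of triples that give $z$ is at most
\[
CN/m+C\,\#B_R\,\eta_kN+C',
\]
where $C'$ does not depend on $N$ or $z$. There are at most $Ce^{\omega N}$ possible $z$. Compare with \eqref{eq:triples}, divide by $Ne^{\omega N}$, and let $N\to\infty$. We obtain
\[
\sum_{a\in A}e^{-\omega|a|}\le\frac Cm+C\,\#B_{R(m)}\,\eta_k .
\]
The right side does not depend on $A$, so we may replace $A$ by $E_k$. Let $k\to\infty$, and then let $m\to\infty$.
\end{proof}

\begin{corollary}\label{cor:cesaro}
If $E$ is avoided, then $\sum_{a\in E\cap B_n}e^{-\omega|a|}=o(n)$.
\end{corollary}
\begin{proof}
The set $E\cap B_n$ is covered by the $E_k$ with $k\le Ln$. The sum over each $E_k$ is finite by Lemma~\ref{lem:few}, and these sums tend to zero by Lemma~\ref{lem:insert}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $S$, and let $\phi:G\to\mathbb R$ be subadditive. There is a constant $\ell_\phi$ such that for every $\eps>0$,
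\[
\lim_{n\to\infty}\nu_n\{g:|\phi(g)-\ell_\phi n|>\eps n\}=0 .
\]
Moreover $\nu_n\{g:\phi(g)>(\ell_\phi+\eps)n\}$ is exponentially small. The same statements hold for the uniform measure on $B_n$.
\end{theorem}
\begin{proof}
By Kingman's theorem, $\phi(x[n])/n$ converges $\mu$-almost surely to a constant $\ell=\ell_\phi$, and $|\ell|\le M$ by \eqref{eq:lip}. Let $0<\eps<1$ and
\[
E(\eps)=\{g:\bigl|\phi(g)-\ell|g|\bigr|>\eps|g|\}.
\]
If $x[j]\in B_RE(\eps)B_R$, then $|\phi(x[j])-\ell j|\ge\eps(j-2R)-4MR$ by \eqref{eq:lip}. So $E(\eps)$ is avoided.

Put $\theta=\eps/(2M)$. If $g\in E(2\eps)\cap S_n$ and $(1-\theta)n\le j\le n$, then $g[j]\in E(\eps)$, again by \eqref{eq:lip}. Summing Corollary~\ref{cor:cut}(b) over these $j$ gives
\[
\frac{\theta n}{Q}\,\nu_n(E(2\eps))\le\sum_{a\in E(\eps)\cap B_n}e^{-\omega|a|}.
\]
The right side is $o(n)$ by Corollary~\ref{cor:cesaro}. This proves the first assertion.

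For the second, take every $J_p$ equal to $E(\eps)\cap S_n$, with $n$ fixed so large that Corollary~\ref{cor:blocks} applies with this $\theta$. Outside an exponentially small subset of $S_N$, fewer than $\theta r$ of the $r$ blocks are bad. Every block has $\phi\le Mn$, and the blocks that are not bad have $\phi\le(\ell+\eps)n$. Subadditivity then gives
\[
\phi(g)\le(\ell+\eps+2M\theta)rn+O(1)=(\ell+2\eps)N+O(1).
\]
The statements for balls follow from the remark after Theorem~\ref{thm:growth}.
\end{proof}

For general $\phi$ we do not obtain a rate for the lower tail. The next section provides one for displacement in an admissible action.

\section{Displacement and translation length}

Let $\ell$ be the constant of Theorem~\ref{thm:main} for $\phi(g)=\|g\|$. Then $0\le\ell\le L$.

\begin{lemma}\label{lem:pos}
We have $\ell>0$.
\end{lemma}
\begin{proof}
Suppose $\ell=0$ and let $\eps>0$. For all large $j$, at least half of $S_j$ satisfies $\|g\|\le\eps j$. Hence $\sum_{\|g\|\le\eps n}e^{-\omega|g|}\ge n/2-O(1)$. For small $\eps$ this contradicts Lemma~\ref{lem:few}.
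\end{proof}

\begin{lemma}\label{lem:early}
Given $\eps,\theta\in(0,1)$, there are $\eta>0$ and $R$ such that the following holds for all large $n$. Every $g\in S_n$ outside a set of $\nu_n$-measure at most $\theta$ has a marker $u\in\Gamma_2(1,g)$ with $\|u\|\ge\eta n$ and $|g[j]^{-1}u|\le R$ for some $j\le\eps n$.
\end{lemma}
\begin{proof}
Fix $\eta>0$ and $m$, and let $R=R(m)$. With probability tending to one,
\begin{equation}\label{eq:straight}
(1|g)_{g[j]}\le\eta n\qquad\text{for all }0\le j\le n .
\end{equation}
Indeed, the left side equals $\frac12(\|g[j]\|+\|g[j,n]\|-\|g\|)$. For $j=\lfloor\alpha n\rfloor$ with $\alpha$ fixed, this is $o(n)$ in probability by Theorem~\ref{thm:main} and Corollary~\ref{cor:cut}(a). It is $L$-Lipschitz in $j$, so finitely many $\alpha$ suffice.

Let $E$ be the set of $g\in S_n$ that satisfy \eqref{eq:straight} and have no marker of the required kind. Let $g\in E$ and $y=g[j]$ with $j\le\eps n$. Then $(y|g)\ge\|y\|-\eta n$. By Lemma~\ref{lem:transfer}(a), each marker in $\Gamma_1(1,y)$ with position in $[\eta n,\|y\|-\eta n-\lambda]$ belongs to $\Gamma_2(1,g)$. Since $g\in E$, such a marker must be exceptional when Lemma~\ref{lem:track} is applied to the normal form of $y$. Together with Lemma~\ref{lem:sparse}, this shows that
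\[
\#\Gamma_1(1,y)\le C(\eta n+n/m+1).
\]
Sum Corollary~\ref{cor:cut}(b) over $j\le\eps n$ and apply Lemma~\ref{lem:few}. The result is
\[
\eps n\,\nu_n(E)\le C(\eta n+n/m+1).
\]
It remains to take $\eta$ small and $m$ large.
\end{proof}

\begin{corollary}\label{cor:shadow}
For every $\eps>0$, we have $\sup_{h\in G}\nu_n\{g:(g|h)\ge\eps n\}\to0$.
\end{corollary}
\begin{proof}
We may assume $\eps<1$. Apply Lemma~\ref{lem:early} with $\eps/(2L)$ and an arbitrary $\theta$. The marker $u$ it provides has $\|u\|\le\eps n/2+LR$. If $(g|h)\ge\eps n$ and $n$ is large, then $u\in\Gamma_3(1,h)$ by Lemma~\ref{lem:transfer}(a).

For fixed $h$ this leaves at most $C(n+1)$ choices of $u$. So there are at most $C(n+1)\#B_R$ choices for the prefix $g[j]$, each of length at least $\eta n/L-R$. A given prefix of length $j$ has probability at most $Qe^{-\omega j}$. The supremum is therefore at most $\theta+o(1)$.
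\end{proof}

From here we follow the usual route for random walks, from shadows to linear progress to translation length; compare \cite{MT}. We need one standard fact. If $P=(g^{-1}|g)$ and $\|g\|>2P+2\delta$, then
\begin{equation}\label{eq:powers}
(g^{-i}|g)\le P+\delta\quad(i\ge0),\qquad\text{and hence}\qquad\tau(g)\ge\|g\|-2P-2\delta .
\end{equation}
To see this, assume the first inequality for $i-1$. Then $(g^{-1}|g^{-i})=\|g\|-(g^{-(i-1)}|g)>P+\delta$. Applying \eqref{eq:hyp} to $g^{-1},g^{-i},g$ gives the inequality for $i$. The bound on $\tau$ follows from $\|g^{i+1}\|=\|g^i\|+\|g\|-2(g^{-i}|g)$.

\begin{theorem}\label{thm:hyp}
Let $G$ have an admissible action, and let $S$ be any finite symmetric generating set. There is $\ell>0$ such that for every $\eps>0$, all elements of $S_n$ outside an exponentially small proportion satisfy
\[
(\ell-\eps)n\le\tau(g)\le\|g\|\le(\ell+\eps)n\qquad\text{and}\qquad(g^{-1}|g)\le\eps n .
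\]
The same holds in $B_n$.
\end{theorem}
\begin{proof}
Positivity is Lemma~\ref{lem:pos}, the upper bound on $\|g\|$ is part of Theorem~\ref{thm:main}, and $\tau(g)\le\|g\|$ always holds. Let $0<\eps<\ell/10$. For $h,p\in G$ put
\[
J_p=\{y\in S_n:\|hpy\|<\|hp\|+(\ell-3\eps)n\}.
\]
We have $\|hpy\|=\|hp\|+\|y\|-2((hp)^{-1}|y)$. By Theorem~\ref{thm:main} and Corollary~\ref{cor:shadow}, $\nu_n(J_p)\to0$ uniformly in $h$ and $p$. Fix $n$ so large that Corollary~\ref{cor:blocks} applies with $\theta=\eps/(2L)$. Any block lowers the displacement by at most $Ln$. So outside a subset of $S_N$ of measure at most $Q2^{-\lfloor N/n\rfloor}$,
\[
\|hg\|\ge\|h\|+(\ell-4\eps)N-2Ln .
\]
Taking $h=1$ gives the exponential lower tail for $\|g\|$. Since $\eps$ is arbitrary, combining the last display with the upper tail also shows that for every $\eps>0$,
\begin{equation}\label{eq:expshadow}
\sup_h\nu_N\{g:(h^{-1}|g)>\eps N\}\quad\text{is exponentially small.}
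\end{equation}

Now cut $g\in S_N$ into $g_1=g[\lfloor N/2\rfloor]$ and $g_2=g_1^{-1}g$. By Corollary~\ref{cor:cut}(a), the two tail bounds and \eqref{eq:expshadow}, outside an exponentially small set we have
\[
\bigl|\|g_i\|-\ell N/2\bigr|\le\eps N,\qquad\bigl|\|g\|-\ell N\bigr|\le\eps N,\qquad(g_2^{-1}|g_1)\le\eps N .
\]
Then $(g_1|g)$ and $(g_2^{-1}|g^{-1})$ are both at least $(\ell-3\eps)N/2$. Two applications of \eqref{eq:hyp} give
\[
\eps N\ge(g_2^{-1}|g_1)\ge\min\{(g_2^{-1}|g^{-1}),\,(g^{-1}|g),\,(g|g_1)\}-2\delta .
\]
For large $N$ this forces $(g^{-1}|g)\le\eps N+2\delta$. By \eqref{eq:powers}, $\tau(g)\ge(\ell-3\eps)N-6\delta$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:generic}
Let $G$ be the mapping class group of a closed oriented surface of genus at least two, or $\mathrm{Out}(F_r)$ with $r\ge3$. For every finite symmetric generating set, the proportion of elements of $B_n$ that are not pseudo-Anosov, respectively not fully irreducible, is exponentially small.
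\end{corollary}
\begin{proof}
The actions on the curve graph \cite{MM,BF} and on the free factor graph \cite{BFe} are admissible. Their loxodromic elements are exactly the pseudo-Anosov and the fully irreducible elements. Apply Theorem~\ref{thm:hyp}.
\end{proof}

For the last corollary, let $X$ be the curve graph and let $(\mathcal T,d_T)$ be Teichm\"uller space with the Teichm\"uller metric. We use three known facts.
\begin{itemize}
\item A pseudo-Anosov element $g$ has an axis in $\mathcal T$, along which it translates by $\log\operatorname{str}(g)$, where $\operatorname{str}(g)$ is its stretch factor \cite{Bers}.
\item The map $\Upsilon:\mathcal T\to X$ that picks a shortest curve is coarsely Lipschitz and coarsely equivariant. It sends geodesics to unparametrized quasi-geodesics with uniform constants \cite{MM}.
\item The axis $\mathcal A$ of $f$ is strongly contracting \cite{Minsky}. Consequently there is $K_0$ with the following property. If $p,q\in\mathcal A$ are nearest points to $x,y\in\mathcal T$ and $d_T(p,q)\ge K_0$, then $[x,y]$ passes within $K_0$ of $p$, and
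\begin{equation}\label{eq:minsky}
d_T(x,y)\ge d_T(x,p)+d_T(p,q)+d_T(q,y)-K_0 .
\end{equation}
\end{itemize}

\begin{corollary}\label{cor:stretch}
Let $G$ be the mapping class group of a closed oriented surface of genus at least two, with any finite symmetric generating set. There is $\ell_T>0$ such that for every $\eps>0$, the proportion of elements of $B_n$ that are pseudo-Anosov and satisfy $|\log\operatorname{str}(g)-\ell_Tn|\le\eps n$ tends to one.
\end{corollary}
\begin{proof}
Take $x_0\in\mathcal A$ and $o=\Upsilon(x_0)$. Let $\phi(g)=d_T(x_0,gx_0)$ and $\ell_T=\ell_\phi$. Since $\Upsilon$ is coarsely Lipschitz, Lemma~\ref{lem:pos} gives $\ell_T>0$.

We claim that if $F=f^k$ is chosen with $k$ large enough, there is $K$ such that
\begin{equation}\label{eq:additive}
\phi(g^{-1}u)+\phi(u^{-1}h)\le\phi(g^{-1}h)+K\qquad\text{for all }u\in\Gamma_3(g,h).
\end{equation}
By invariance we may take $u=1$. In this paragraph and the next, $O(1)$ is independent of $k,g,h$. Choose $i(g)\in\mathbb Z$ such that $f^{i(g)}x_0$ is within one period of a point of $\mathcal A$ nearest to $gx_0$. The second and third facts above give $(g|f^j)_{f^{i(g)}}=O(1)$ for all $j$. Since $\|f^j\|=|j|\tau(f)+O(1)$, it follows that
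\[
d(g,f^j)=d(g,f^{i(g)})+|j-i(g)|\,\tau(f)+O(1),
\]
and likewise for $h$.

By \eqref{eq:defect}, $(g|F)_1\le D_3$ and $(1|h)_F\le D_3$. For large $k$ these inequalities imply $i(g)\le O(1)$ and $i(h)\ge k-O(1)$. So the points of $\mathcal A$ nearest to $gx_0$ and $hx_0$ are at least $K_0$ apart, and $x_0$ is within $O(1)$ of the segment between them. Now \eqref{eq:minsky} gives \eqref{eq:additive}.

Let $\eps,\theta\in(0,1)$, and take $\eta$ and $R$ from Lemma~\ref{lem:early}. By that lemma and Theorem~\ref{thm:hyp}, for large $n$ the following holds with $\nu_n$-probability at least $1-2\theta$. The element $g$ is pseudo-Anosov, \eqref{eq:powers} applies to it, and it has a marker $u\in\Gamma_2(1,g)$ with
\[
|u|\le\eps n+R,\qquad\|u\|\ge\eta n\ge(g^{-1}|g)+\delta+2D_2 .
\]
By \eqref{eq:powers} and Lemma~\ref{lem:transfer}(b), $u\in\Gamma_3(g^{-i},g)$ for every $i\ge0$. So \eqref{eq:additive} and \eqref{eq:lip} give
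\[
\phi(g^{i+1})\ge\phi(g^iu)+\phi(u^{-1}g)-K\ge\phi(g^i)+\phi(g)-2M|u|-K .
\]
Since $\log\operatorname{str}(g)=\lim_i\phi(g^i)/i$, we conclude that
\[
\phi(g)-2M(\eps n+R)-K\le\log\operatorname{str}(g)\le\phi(g).
\]
As $\eps$ and $\theta$ are arbitrary, the corollary follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
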